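\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\def \C {\mathbb C}
\def \R {\mathbb R}
\def \Q {\mathbb Q}
\def \Z {\mathbb Z}
\def \P {\mathbb P}
\def \O {\mathcal O}
\def \e {\epsilon}

\begin{document}

\title{Note on Chow stability of the powers of a polarization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Chow stability of $(X,L^k)$ need not become independent of $k$, or even periodic in $k$, when $X$ is smooth and $(X,L)$ has finitely many automorphisms. In one example, for large $k$, the pair is unstable when $k$ is a Fibonacci number and stable otherwise.
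\end{abstract}

\section{Introduction}

Let $(X,L)$ be a polarized complex manifold. Each large $k$ gives a projective embedding of $X$, and Mumford \cite{Mu2} called $(X,L)$ asymptotically stable if the Chow points of these embeddings are stable for all large $k$. The definition raises a basic question: does the stability of $(X,L^k)$ eventually stop depending on $k$? This is so for curves \cite{Mu2} and canonically polarized surfaces \cite{Gi}. By Donaldson's theorem \cite{Do1}, it is so whenever $c_1(L)$ contains a constant scalar curvature K\"ahler metric and $Aut(X,L)$ is finite. If such a metric exists but there are continuous automorphisms, then by Mabuchi \cite{Ma} and Futaki \cite{Fu} the pair is either polystable for all large $k$ or unstable for all large $k$. The second case does occur \cite{OSY}, \cite{DZ}. A K-unstable manifold is Chow unstable for all large multiples of some integer \cite{RT}.\\

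In general the question has remained open. Wang and Xu \cite{WX} showed that the semistable \emph{limit} of a degenerating family can keep changing with $k$, but this does not concern a fixed manifold. Della Vedova and Zuddas \cite[\S 1]{DZ} pointed out that a manifold which is not asymptotically semistable might still be balanced for an unbounded sequence of powers, and that no example was known. We show that this happens, and that the set of stable powers can be prescribed by a Diophantine inequality.

\begin{thm}\label{thm}
Let $\beta>0$ with $\beta^2\in\Q$, let $\delta\in\{0,\frac12\}$, and let $\Phi\in\Q[k,x]$ be even in $x$ and of the form
$$\Phi(k,x)=(x^2-\beta^2k^2)^2+(\text{terms of total degree at most }3).$$
There is a polarized manifold $(X,L)$, with $Aut(X,L)$ finite, such that for all sufficiently large $k$:
\begin{enumerate}
\item if $\Phi(k,x)>0$ for every $x\in\Z+\delta k$, then $(X,L^k)$ is Chow stable;
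\item if $\Phi(k,x)<0$ for some $x\in\Z+\delta k$, then $(X,L^k)$ is Chow unstable.
\end{enumerate}
\end{thm}

Particular choices of $\Phi$ give the following.

\begin{cor}\label{cor}
Each of the following occurs, for large $k$, for some polarized manifold $(X,L)$ with finite automorphism group.
\begin{enumerate}
\item $(X,L^k)$ is unstable if $k$ is even, and stable otherwise.
\item $(X,L^k)$ is unstable if $k$ is a Fibonacci number, and stable otherwise.
\item $(X,L^k)$ is stable if $k$ is a Pell number $1,2,5,12,29,\dots$, and unstable otherwise.
\item In every arithmetic progression the unstable powers have density $\theta$ and the stable powers have density $1-\theta$, where $\theta\in(0,1)$ is a prescribed rational number.
\end{enumerate}
\end{cor}

Every positive integer divides infinitely many Fibonacci numbers and infinitely many Pell numbers. So in the last three cases the oscillation survives when $L$ is replaced by any power. Chow stability implies Hilbert stability and Hilbert semistability implies Chow semistability (see \cite{RT}), so the same statements hold for Hilbert stability.\\

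The method comes from Sun's proof \cite{Su} that a Fano manifold with a smooth anti-canonical divisor is K-semistable at angle zero. He splits the sections of $L^k$ by their order of vanishing along the divisor, degenerates to a chain of ruled varieties joining consecutive pieces, and estimates the center of mass one link at a time. The resulting embedding is approximately balanced. We apply this to certain $\P^1$ bundles, with two changes: a link may skip pieces, and each slice of a link is balanced exactly, by metrics depending on the slice. Chow stability is thereby reduced, with no error term, to finitely many inequalities between a sum and an integral. They resemble Ono's inequalities for toric manifolds \cite{On}. We then choose the base of the bundle so that these inequalities reproduce $\Phi$.

The leading term of the inequalities has a double zero at $\beta$. Ruled manifolds whose extremal polynomial has an irrational double zero go back to Apostolov, Calderbank, Gauduchon and T{\o}nnesen-Friedman \cite{ACGT}. The same phenomenon underlies Liu's recent counterexample \cite{Li} to the Yau-Tian-Donaldson conjecture. Here we have to control four further terms of the expansion, and to prove stability at each individual level.\\

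\section{Chow weights and balanced embeddings}

Let $(Z,A)$ be a polarized manifold of dimension $d$, and let $U$ be a vector space with a linear map to $H^0(Z,A)$ whose image embeds $Z$. A \emph{system of weights} $\rho$ on $U$ is a basis $s_\alpha$ together with integers $\rho_\alpha$. It defines a one parameter subgroup of $GL(U)$, and a decreasing filtration whose $t$-th step is spanned by the $s_\alpha$ with $\rho_\alpha\geq t$. We write $\bar\rho$ for the mean of the $\rho_\alpha$.

For large $m$ the monomials of degree $m$ in the $s_\alpha$ span $H^0(Z,A^m)$. Let $\mathcal F^t$ be the span of the monomials of weight at least $t$. The \emph{total weight} of $H^0(Z,A^m)$ is $w(m)=\sum_t t\dim\mathcal F^t/\mathcal F^{t+1}$, and we put
$$E(Z,\rho)=\lim_{m\rightarrow\infty}\frac{w(m)}{m\,h^0(Z,A^m)}.$$
This depends only on the filtration of $U$.

\begin{defi}
When $U=H^0(Z,A)$, the \emph{Chow weight} of $\rho$ is
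$$CH(Z,\rho)=E(Z,\rho)-\bar\rho.$$
The pair $(Z,A)$ is \emph{Chow stable} if $CH(Z,\rho)>0$ for all nonconstant $\rho$, and \emph{Chow unstable} if $CH(Z,\rho)<0$ for some $\rho$. It is \emph{Chow polystable} if the $SL(U)$ orbit of its Chow form is closed.
\end{defi}

By \cite[\S 2]{Mu2} these are the usual notions of geometric invariant theory. In particular, stable means polystable with finite stabilizer. We shall use Kempf's theorem \cite[\S\S 3--4]{Ke} in the following form.

\begin{thm}\label{kempf}
Let $G\subset SL(U)$ be a reductive subgroup which fixes the Chow form up to roots of unity. If $(Z,A)$ is not polystable, there is a system of weights $\rho$ commuting with $G$ such that $CH(Z,\rho)\leq0$ and the corresponding one parameter subgroup does not preserve $Z$.
\end{thm}

(The roots of unity are removed by taking a tensor power of the Chow form.)\\

Now fix a Hermitian metric on $U$, and let $\omega$ be the induced Fubini-Study form on $Z$. By the Gram-Schmidt process we may make the basis $s_\alpha$ orthonormal without changing the filtration. The monotonicity of the Chow weight along a one parameter subgroup (\cite{Do2}, \cite[\S 2]{Su}) says that
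\begin{equation}\label{mono}
E(Z,\rho)\geq\frac{1}{\int_Z\omega^d}\int_Z\frac{\sum\rho_\alpha|s_\alpha|^2}{\sum|s_\alpha|^2}\,\omega^d,
\end{equation}
with equality only if the subgroup defined by this orthonormal basis preserves $Z$.

We call the metric \emph{balanced with respect to a measure $\nu$} on $Z$ if the matrix
$$\int_Z\frac{s_\alpha\bar s_{\alpha'}}{\sum|s_{\alpha''}|^2}\,d\nu$$
is scalar for an orthonormal basis. It is \emph{balanced} if this holds for $\nu=\omega^d$, and then the right hand side of (\ref{mono}) is $\bar\rho$. A balanced metric on $H^0(Z,A)$ exists if and only if $(Z,A)$ is Chow polystable \cite{Zh}, \cite{Lu}.

\begin{defi}
A polarized manifold $(B,\Theta)$ is \emph{good} if $c_1(\Theta)$ contains a K\"ahler metric of constant scalar curvature and $B$ has no nonzero holomorphic vector fields. We denote by $p_r(B,\Theta)$ the sum of the $r$-th powers of the roots of its Hilbert polynomial.
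\end{defi}

A product of good manifolds is good, and $p_r$ is additive under products. If $(B,\Theta)$ is good, then $(B,\Theta^l)$ is Chow stable for all large $l$ by \cite{Do1}.\\

\section{Proof of the main theorem}

We need two lemmas on good manifolds. Their proofs are given at the end of the section.

\begin{lem}\label{pair}
Let $(B,\Theta)$ be good. For all sufficiently large $l,l'$ and all positive integers $b,b'$, there are Hermitian metrics on $H^0(B,\Theta^l)$ and $H^0(B,\Theta^{l'})$, with Fubini-Study forms $\omega$ and $\omega'$, which are both balanced with respect to $(b\omega+b'\omega')^{\dim B}$.
\end{lem}

\begin{lem}\label{roots}
There are an integer $s$ and a constant $c>0$ with the following property. For all sufficiently large $n$, and all rational numbers $\pi_1,\dots,\pi_5$ with $|\pi_r|\leq cn^{2r}$, there is a good $(B,\Theta)$ of dimension $n+s$ with $p_r(B,\Theta)=\pi_r$ for $1\leq r\leq5$.
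\end{lem}

Fix $\lambda\in\Z+\delta$ with $\lambda>\beta$. For $i=0,1,2$ let $(B_i,\Theta_i)$ be a good manifold of dimension $n_i>0$ with Hilbert polynomial $h_i$, and let $a_i>\lambda$ lie in $\Z+\lambda$. These will be chosen later. Put
$$I_k=\{-\lambda k,-\lambda k+1,\dots,\lambda k\},\qquad B=\prod_i(B_i\times B_i),\qquad d=\dim B,$$
and for $x\in I_k$ put
$$A_{k,x}=\boxtimes_i\big(\Theta_i^{a_ik+x}\boxtimes\Theta_i^{a_ik-x}\big),\qquad V_{k,x}=H^0(B,A_{k,x}).$$
All the exponents are integers and are at least $k$. Let $M=\boxtimes_i(\Theta_i\boxtimes\Theta_i^{-1})$, and let $Y=\P(\O\oplus M)$, polarized by $L_Y=\O(2\lambda)\otimes A_{1,-\lambda}$. The splitting of the sections by their order of vanishing along one of the two distinguished divisors of $Y$ is
$$H^0(Y,L_Y^k)=\bigoplus_{x\in I_k}V_{k,x}.$$
The group $\C^*$ acts, with weight $2x$ on $V_{k,x}$. Neither $M$ nor $M^{-1}$ has sections, so this action accounts for all holomorphic vector fields on $Y$. Exchanging the two copies of each $B_i$ gives an involution of the section ring, hence an involution $\iota$ of $(Y,L_Y)$. It maps $V_{k,x}$ to $V_{k,-x}$.

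For large $k$ the dimension of $V_{k,x}$ is
$$N_k(x)=\prod_ih_i(a_ik+x)\,h_i(a_ik-x).$$
Its leading term is a constant times $k^dP(x/k)$, where
$$P(z)=\prod_i(1-z^2/a_i^2)^{n_i}.$$
Let $\mu_k$ be the probability measure on $[-\lambda k,\lambda k]$ proportional to $P(x/k)dx$. Let $\nu_k$ be the probability measure on $I_k$ proportional to $N_k$. Both are even, so affine functions have the same integral against both. For $y\in I_k$ define
$$W_k(y)=\int(x-y)_+\,d\nu_k-\int(x-y)_+\,d\mu_k.$$
Then $W_k$ is even and vanishes at $\pm\lambda k$.

\begin{prop}\label{chain}
Let $k$ be sufficiently large. If $W_k(y)>0$ for all $y\in I_k$ with $|y|<\lambda k$, then $(Y,L_Y^k)$ is Chow polystable. If $W_k(y)<0$ for some $y$, there is a system of weights commuting with $\iota$ whose Chow weight is negative.
\end{prop}

\begin{proof}
Suppose first that $\rho$ has the constant value $f(x)$ on $V_{k,x}$, where $f$ is concave on $[-\lambda k,\lambda k]$. A monomial in $V_{mk,\xi}$ has weight at most $mf(\xi/m)$. So $E(Y,\rho)\leq\int f\,d\mu_k$, with equality when $f$ is affine. Taking $f(x)=-(x-y)_+-(-x-y)_+$ gives $CH(Y,\rho)\leq2W_k(y)$, which proves the second statement. Taking $f$ affine shows that $\C^*$ fixes the Chow form.

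To prove the first statement we apply Theorem \ref{kempf} with $G=\C^*$. So let $\rho$ be a sum of systems $\rho_x$ on the $V_{k,x}$. After adding a constant we may assume that all weights are nonnegative. Put $f(x)=\bar\rho_x$, so that $\bar\rho=\int f\,d\nu_k$. Let $w(m,\xi)$ be the total weight of $V_{mk,\xi}$. For real $x$ with $|x|<\lambda k$ let $\xi_m$ be a point of $I_{mk}$ nearest to $mx$, and set
$$g(x)=\liminf_{m\rightarrow\infty}\frac{w(m,\xi_m)}{m\dim V_{mk,\xi_m}}.$$
By Fatou's lemma,
\begin{equation}\label{fatou}
E(Y,\rho)\geq\int g\,d\mu_k.
\end{equation}

We bound $g$ from below using the link which joins the images of $B$ in $\P(V_{k,y}^*)$ and $\P(V_{k,y'}^*)$, for $y,y'\in I_k$. Let $b,b'\geq0$ be integers, not both zero. The slice of the link at $x_0=(by+b'y')/(b+b')$ is $B$, embedded by
$$U=V_{k,y}^{\otimes b}\otimes V_{k,y'}^{\otimes b'}.$$
Give $U$ the weights induced by $\rho_y$ and $\rho_{y'}$, and let $e$ be the resulting invariant $E(B,\cdot)$ divided by $b+b'$.

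Suppose $b,b'>0$. Apply Lemma \ref{pair} to each of the six factors of $B$, and take the tensor product metrics on $V_{k,y}$ and $V_{k,y'}$. The Fubini-Study volume form of $U$ is a constant times the product of the six measures in the lemma. So both metrics are balanced with respect to it. The function integrated in (\ref{mono}) is $b$ times the function for $\rho_y$ plus $b'$ times the function for $\rho_{y'}$. Hence
\begin{equation}\label{slice}
e\geq\frac{bf(y)+b'f(y')}{b+b'}.
\end{equation}
If $(b,b')=(1,0)$ we use a product of balanced metrics instead. Since $B$ has no vector fields, we get $e>f(y)$ unless $\rho_y$ is constant.

Now let $x=(1-\eta)x_0+\eta x_1$, with $0<\eta<1$ and $|x_1|<\lambda k$. Put
$$l=\lfloor(1-\eta)m/(b+b')\rfloor,\qquad m'=m-l(b+b').$$
For large $m$ the number $\xi'=\xi_m-l(b+b')x_0$ lies in $I_{m'k}$, so $V_{m'k,\xi'}$ contains a nonzero monomial. Multiplication by it embeds $H^0(B,(A_{k,y}^b\otimes A_{k,y'}^{b'})^l)$ into $V_{mk,\xi_m}$ without decreasing weights. As all weights are nonnegative, we obtain
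\begin{equation}\label{link}
g(x)\geq(1-\eta)^{d+1}\,\frac{P(x_0/k)}{P(x/k)}\,e.
\end{equation}
Given $x\in(y,y')$, let $\eta\rightarrow0$ and choose $b,b'>0$ with $|x-x_0|=o(\eta)$. Then (\ref{slice}) and (\ref{link}) show that $g(x)$ is at least the linear interpolation of $f(y)$ and $f(y')$.

Let $\hat f$ be the least concave function on $[-\lambda k,\lambda k]$ with $\hat f\geq f$ on $I_k$. Its graph is a chain of such links, so $g\geq\hat f$ almost everywhere. Write $\hat f$ as an affine function minus $\sum c_y(x-y)_+$, where $y$ runs over the interior points of $I_k$ and $c_y\geq0$. By (\ref{fatou}),
$$CH(Y,\rho)\geq\int(g-\hat f)\,d\mu_k+\sum_yc_yW_k(y)+\int(\hat f-f)\,d\nu_k.$$
All three terms are nonnegative. If $CH(Y,\rho)\leq0$, then $f=\hat f$ is affine and $g=f$ almost everywhere. If some $\rho_y$ were not constant, (\ref{link}) with $(b,b')=(1,0)$ would give $g>f$ on an interval adjacent to $y$. So $\rho$ is the scalar $f(x)$ on $V_{k,x}$, with $f$ affine, and its subgroup preserves $Y$. By Theorem \ref{kempf}, $(Y,L_Y^k)$ is polystable.
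\end{proof}

Next we remove the $\C^*$ action. Let $\pi:\tilde C\rightarrow C$ be an isogeny of elliptic curves of degree two, with deck transformation $\tau$, and let $\Theta_C$ be a line bundle of degree one on $C$. The involution $(\iota,\tau)$ acts freely on $Y\times\tilde C$. We define
$$X=(Y\times\tilde C)/(\iota,\tau),$$
and let $L$ be the descent of $L_Y\boxtimes\pi^*\Theta_C$. Since $\iota$ reverses the generator of $\C^*$, the only vector fields on $X$ come from translations of $\tilde C$. These have no zeros, so $Aut(X,L)$ is finite.

\begin{prop}\label{finite}
Let $k$ be sufficiently large. If $W_k(y)>0$ for all $y\in I_k$ with $|y|<\lambda k$, then $(X,L^k)$ is Chow stable. If $W_k(y)<0$ for some $y$, then it is Chow unstable.
\end{prop}

\begin{proof}
Let $V_k^\pm$ be the eigenspaces of $\iota$ on $H^0(Y,L_Y^k)$, and $U_k^\pm$ those of $\tau$ on $H^0(\tilde C,\pi^*\Theta_C^k)$. Each $U_k^\pm$ is the space of sections of a line bundle of degree $k$ on $C$, and
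$$H^0(X,L^k)=(V_k^+\otimes U_k^+)\oplus(V_k^-\otimes U_k^-).$$
A system of weights $\rho$ on $H^0(Y,L_Y^k)$ commuting with $\iota$ induces a system $\rho_X$ on this space, acting on the factors $V_k^\pm$. Multiplication of sections is surjective for line bundles of degree at least three on $C$. So the $t$-th step of the filtration of $H^0(X,L^{mk})$ is
$$(\mathcal F^tV_{mk}^+\otimes U_{mk}^+)\oplus(\mathcal F^tV_{mk}^-\otimes U_{mk}^-).$$
Since $\dim U_{mk}^+=\dim U_{mk}^-$ for every $m$, we get
\begin{equation}\label{same}
CH(X,\rho_X)=CH(Y,\rho).
\end{equation}
The second statement now follows from Proposition \ref{chain}.

For the first we use theta groups, as in Kempf's treatment of abelian varieties \cite{Ke}. Consider the pairs consisting of a translation of $\tilde C$ lying over a $k$-torsion point of $C$, and a lift to $\Theta_C^k$ of the translation by that point. They form a group which acts on $(X,L^k)$. It acts on each $U_k^\pm$ through the full theta group of the corresponding line bundle, hence irreducibly \cite[\S 1]{Mu1}. The two representations are not isomorphic, because the group contains $\tau$. The elements of determinant one form a finite group $G$ with the same commutant. So every system of weights commuting with $G$ has the form $\rho_X$.

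Suppose $(X,L^k)$ is not stable. Its stabilizer is finite, so it is not polystable. By Theorem \ref{kempf} and (\ref{same}), there is a nonconstant $\rho$ commuting with $\iota$ such that $CH(Y,\rho)\leq0$. But $(Y,L_Y^k)$ is polystable, and so has a balanced metric. By the equality case of (\ref{mono}), the filtration of $\rho$ is that of a subgroup preserving $Y$. It is therefore the filtration by a nonconstant affine function of $x$. Such a filtration is not invariant under $\iota$, a contradiction.
\end{proof}

It remains to choose the base so that $W_k(y)$ has the sign of $\Phi(k,y)$. Put $\e=1/k$, $x=kz$ and $y=ku$. A polynomial of degree $n$ whose roots have power sums $p_r$ equals a constant times $l^n\exp(-\sum_rp_r/(rl^r))$ for large $l$. Hence
\begin{equation}\label{expand}
\frac{N_k(kz)}{N_k(0)}=P(z)\exp\Big(-\sum_{r\geq1}\frac{\e^r}{r}S_r(z)\Big),
\end{equation}
where
$$S_r=\sum_ip_r(B_i,\Theta_i)\,\psi_{r,a_i},\qquad\psi_{r,a}(z)=(a+z)^{-r}+(a-z)^{-r}-2a^{-r}.$$
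For a polynomial $q$, the Euler-Maclaurin formula expresses $\e\sum q(z)$, summed over $z=u,u+\e,\dots,\lambda$, as the finite sum
$$\int_u^\lambda q\,dz+\frac\e2\big(q(u)+q(\lambda)\big)+\sum_{j\geq1}\frac{\mathsf B_{2j}\,\e^{2j}}{(2j)!}\big(q^{(2j-1)}(\lambda)-q^{(2j-1)}(u)\big),$$
where the $\mathsf B_{2j}$ are the Bernoulli numbers. It follows that
$$W_k(ku)=kF(\e,u),\qquad F(\e,u)=\sum_{r\geq1}\e^rF_r(u).$$
Here $F$ is a polynomial in $u$ whose coefficients are rational functions of $\e$, defined over $\Q$ and regular at $0$. Since $W_k$ is even and vanishes at $\pm\lambda k$, each $F_r$ is even and vanishes at $\pm\lambda$. All this makes sense for arbitrary $h_i\in\Q[l]$ of degree $n_i$, whether or not they are Hilbert polynomials.

Let $v=\int_{-\lambda}^\lambda P\,dz$. For an even function $S$ define
$$TS(u)=\int_u^\lambda(z-u)\big(S(z)-\bar S\big)P(z)\,dz,\qquad\bar S=\frac1v\int_{-\lambda}^\lambda SP\,dz.$$
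Then $TS$ is even, vanishes doubly at $\pm\lambda$, and satisfies $(TS)''=(S-\bar S)P$. From (\ref{expand}) we read off
\begin{equation}\label{triangular}
vF_r=-\frac1r\,TS_r+R_r,
\end{equation}
where $R_r$ depends only on $P,S_1,\dots,S_{r-1}$, and depends on them continuously in $C^\infty[-\lambda,\lambda]$. For $r=1$ the formula gives
\begin{equation}\label{first}
vF_1''=-\big(S_1-\bar S_1+P(\lambda)/v\big)P,\qquad vF_1'(\lambda)=-P(\lambda)/2.
\end{equation}

Write
$$D(\e,u)=\e^4\Phi(1/\e,u/\e)=D_0(u)+\e D_1(u)+\dots+\e^4D_4(u).$$
The $D_j$ are even polynomials over $\Q$, and $D_0=(u^2-\beta^2)^2$.

\begin{prop}\label{tune}
The $(B_i,\Theta_i)$ and $a_i$ can be chosen so that
\begin{equation}\label{goal}
F(\e,u)\equiv\e\,(\lambda^2-u^2)\,D(\e,u)\sum_{j=0}^4\e^jQ_j(u)\pmod{\e^6},
\end{equation}
where the $Q_j$ are even polynomials and $Q_0>0$ on $[-\lambda,\lambda]$.
\end{prop}

\begin{proof}
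Let $n$ be a large integer, and choose $a\in\Z+\lambda$ with $a=n^{3/5}+O(1)$. Take
$$a_0=\lambda+1,\quad a_1=a,\quad a_2=3a,\qquad n_0=1,\quad n_1=n_2=n+s,$$
with $s$ as in Lemma \ref{roots}. The unknowns are the root $\gamma$ of $h_0$, and the power sums $\pi_{i,r}$ of the roots of $h_i$ for $i=1,2$ and $r\leq5$. Thus
$$S_r=\gamma^r\psi_{r,a_0}+\pi_{1,r}\psi_{r,a}+\pi_{2,r}\psi_{r,3a}.$$
Limits and bounds below refer to $n\rightarrow\infty$, and for functions they are taken in $C^\infty[-\lambda,\lambda]$. Since $n/a^2\rightarrow0$, we have
$$P\rightarrow P_\infty=1-z^2/a_0^2.$$
Let $T_\infty$ be the corresponding limit of $T$. The Taylor series
$$\psi_{r,a}(z)=2a^{-r}\sum_{j\geq1}\binom{r+2j-1}{2j}(z/a)^{2j}$$
shows that, for suitable rational constants $c_r$ and $c_r'$,
$$e_r:=c_ra^{r+2}\psi_{r,a}\rightarrow z^2,\qquad e_r':=c_r'a^{r+4}\big(\psi_{r,a}-3^{r+2}\psi_{r,3a}\big)\rightarrow z^4.$$

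The coefficient of $\e^r$ in (\ref{goal}) requires that
\begin{equation}\label{order}
F_r-(\lambda^2-u^2)\sum_{j=1}^{r-1}D_jQ_{r-1-j}
\end{equation}
be divisible by $(\lambda^2-u^2)D_0$, and it defines $Q_{r-1}$ as the quotient. The polynomial (\ref{order}) is even and vanishes at $\pm\lambda$. So the requirement is that its value at $\beta$, and its derivative at $\beta$ divided by $\beta$, should vanish. As $\beta^2\in\Q$, these are two equations over $\Q$. We solve them for $r=1,\dots,5$ in turn.

For $r=1$ take $S_1=\gamma\psi_{1,a_0}+te_1$. The equations are affine in $(\gamma,t)$. In the limit $S_1=\gamma\psi_{1,a_0}+tz^2$, and $T_\infty S_1$ is a polynomial of degree at most six. If it vanishes doubly at $\beta$, it has eight zeros, so $S_1$ is constant and $\gamma=t=0$. The limiting system is therefore invertible.

For its solution, $F_1$ has degree at most six by (\ref{first}), so
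$$F_1=\kappa(\lambda^2-u^2)(u^2-\beta^2)^2.$$
We have $\kappa>0$ because $F_1'(\lambda)<0$. All roots of $F_1''$ lie in $(-\lambda,\lambda)$, so $F_1''(a_0)<0$. On the other hand (\ref{first}) gives $vF_1''(a_0)=-2\gamma/a_0$. Hence $\gamma>0$ in the limit. For large $n$ the actual system has a unique rational solution, which converges to the limiting one. In particular $\gamma>0$, and $Q_0\rightarrow\kappa>0$. Also $\pi_{1,1}=O(a^3)$ and $\pi_{2,1}=0$.

Let $2\leq r\leq5$, and suppose the earlier $S_j$ and $Q_j$ have been found and are bounded. Take
$$S_r=\gamma^r\psi_{r,a_0}+te_r+t'e_r'.$$
By (\ref{triangular}) the equations are affine in $(t,t')$, with bounded constant terms. To see that their linear part is invertible in the limit, suppose that $T_\infty(tz^2+t'z^4)$ vanishes doubly at $\beta$. It has degree at most eight, so it is a multiple of $(u^2-\lambda^2)^2(u^2-\beta^2)^2$. Its second derivative is divisible by $P_\infty$, and so vanishes at $a_0>\lambda$. By Rolle's theorem the multiple is zero, and then $t=t'=0$. For large $n$ we therefore get a bounded rational solution. Then $S_r$ and $Q_{r-1}$ are bounded, and $\pi_{i,r}=O(a^{r+4})$.

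Finally, $a^3=o(n^2)$, and $a^{r+4}=o(n^{2r})$ for $r\geq2$. Fix $n$ sufficiently large. Lemma \ref{roots} provides $(B_1,\Theta_1)$ and $(B_2,\Theta_2)$ with the required power sums. For $(B_0,\Theta_0)$ take a curve of genus $g\geq2$ and a line bundle with $(g-1)/\deg\Theta_0=\gamma$.
\end{proof}

With this choice the error in (\ref{goal}) is a polynomial in $u$ of bounded degree. It vanishes at $\pm\lambda$ and has coefficients $O(\e^6)$. So for $y=ku\in I_k$ with $|u|<\lambda$ we have, uniformly in $y$,
$$W_k(y)=k^{-4}(\lambda^2-u^2)\big(Q_0(u)+O(k^{-1})\big)\big(\Phi(k,y)+O(k^{-1})\big).$$
The values $\Phi(k,y)$ are rational with bounded denominator. Thus for large $k$ the number $W_k(y)$ has the sign of $\Phi(k,y)$ whenever the latter is nonzero. Moreover $\Phi(k,x)>0$ for $|x|\geq\lambda k$ and large $k$, because $\lambda>\beta$. Since $\Z+\lambda k=\Z+\delta k$, Theorem \ref{thm} follows from Proposition \ref{finite}.\\

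We deduce Corollary \ref{cor}. For (1) take $\delta=0$ and $\Phi=(x^2-k^2/4)^2-1$.

For (2) take $\delta=\frac12$ and $\Phi=(x^2-\frac54k^2)^2-2$. With $x=j-k/2$ this is $(j^2-jk-k^2)^2-2$, which is never zero. It is negative for some integer $j$ exactly when $j^2-jk-k^2=\pm1$ is solvable, that is, when $k$ is a Fibonacci number.

For (3) take $\delta=0$ and
$$16\,\Phi=q_+q_-+10k,\qquad q_\pm=(2x\pm1)^2-2k^2.$$
Among $x\geq0$, the product $q_+q_-$ is negative only for the integer with $2x-1<\sqrt2k<2x+1$. There $q_+$ and $-q_-$ are positive odd integers with sum $8x=4\sqrt2k+O(1)$. One of them equals $1$ exactly when $j^2-2k^2=\pm1$ is solvable, that is, when $k$ is a Pell number. In that case $|q_+q_-|=8x-1<10k$. Otherwise $|q_+q_-|\geq3(8x-3)>10k$.

For (4) take $\delta=0$ and $\Phi=(x^2-2k^2)^2-2\theta^2k^2$. The sign of $\min_x\Phi$ is that of $\mathrm{dist}(\sqrt2k,\Z)-\theta/2+O(k^{-1})$, and Weyl's equidistribution theorem applies.\\

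It remains to prove the two lemmas.

\begin{proof}[Proof of Lemma \ref{pair}]
Let $\mathcal E$ be the Aubin-Mabuchi energy on positively curved metrics $e^{-\varphi}$ on $\Theta$. Its first variation is $\int\dot\varphi\,\omega_\varphi^{\dim B}$, and it is concave along affine segments. For a Hermitian metric $H$ of determinant one on $H^0(B,\Theta^l)$, put
$$\varphi_H=\frac1l\log\sum|s_\alpha|^2,$$
where $s_\alpha$ is an orthonormal basis. Up to a positive factor and an additive constant, $\mathcal E(\varphi_H)$ is the logarithm of the Chow norm \cite{Zh}, \cite{PS}. As $(B,\Theta^l)$ is Chow stable for large $l$, this function of $H$ is bounded below and proper. Define $\varphi_{H'}$ in the same way for $l'$, and put $t=b'l'/(bl+b'l')$. By concavity,
$$\mathcal E\big((1-t)\varphi_H+t\varphi_{H'}\big)\geq(1-t)\mathcal E(\varphi_H)+t\,\mathcal E(\varphi_{H'}).$$
So the left hand side attains a minimum over the pairs $(H,H')$. The curvature of $(1-t)\varphi_H+t\varphi_{H'}$ is a multiple of $b\omega+b'\omega'$. The vanishing of the derivatives in $H$ and in $H'$ at the minimum gives exactly the two balancing conditions.
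\end{proof}

\begin{proof}[Proof of Lemma \ref{roots}]
Write $p=(p_1,\dots,p_5)$. Let $t>0$ act on $\R^5$ by $t\cdot(x_r)=(t^rx_r)$. We use three kinds of good manifolds.

\emph{Curves.} Every positive rational number is the root of the Hilbert polynomial of a polarized curve of genus at least two. Kamke's solution of the Hilbert-Kamke problem \cite{Ka} gives integers $s_0,N$ and constants $0<c_r<C_r$, for $2\leq r\leq5$, with the following property. The system
$$x_1^r+\dots+x_{s_0}^r=Z_r\qquad(1\leq r\leq5)$$
is solvable in nonnegative integers whenever the $Z_r$ are multiples of $N$, $Z_1$ is large, and $c_rZ_1^r<Z_r<C_rZ_1^r$ for $r\geq 2$.

Clearing denominators, we see that all rational points of a nonempty open set are power sums of $s_0$ nonnegative rational numbers. Adding $1$ to each number changes the power sums by an invertible affine map over $\Q$, so we may take the numbers positive. We may also rescale them. Hence there is a nonempty open set $\Omega\subset\{x_1>0\}\subset\R^5$, invariant under the action, each rational point of which is $p$ of a product of $s_0$ good curves.

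\emph{Hypersurfaces of large degree.} A smooth hypersurface of large degree $e$ in $\P^m$, polarized by $\O(1)$, is good by the theorem of Aubin \cite{Au} and Yau \cite{Ya}. Its Hilbert polynomial $h$ satisfies
$$e^{-m}h(el)\rightarrow\big(l^m-(l-1)^m\big)/m!\qquad\text{as }e\rightarrow\infty.$$
Therefore $e^{-1}\cdot p$ tends to the vector $\mathbf h_m$ with entries
$$\mathbf h_{m,r}=\sum_{\zeta^m=1,\ \zeta\neq1}(1-\zeta)^{-r}.$$
We have $\mathbf h_{m,1}=(m-1)/2>0$ and $\mathbf h_{2,r}=2^{-r}>0$, while
$$\mathbf h_{6,2}=-\tfrac5{12},\qquad\mathbf h_{6,3}=-\tfrac{15}8,\qquad\mathbf h_{3,4}=\mathbf h_{3,5}=-\tfrac19.$$
So for each $2\leq r\leq5$ both signs occur in the $r$-th entry.

\emph{A cubic.} The Fermat cubic of dimension $n\geq3$ is K\"ahler-Einstein \cite{AGP} and has no vector fields, so it is good. Its Hilbert polynomial is a constant times
$$(l+1)\cdots(l+n-2)\,\big[(l+n+1)(l+n)(l+n-1)-l(l-1)(l-2)\big].$$
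The $n$ roots are $O(n)$ and have sum $-n(n-1)/2$. Hence
$$n^{-2}\cdot p\rightarrow(-\tfrac12,0,0,0,0).$$

Let $\Sigma$ be the set of finite sums of vectors $t\cdot\mathbf h_m$ with $t>0$ and $m\in\{2,3,6\}$. Its projection to the last four coordinates is dense. Indeed, take $q$ copies of $t\cdot\mathbf h_m$, with $qt^r$ fixed and $q$ large. For a suitable $m$ this changes the $r$-th coordinate by any prescribed amount, and the higher coordinates arbitrarily little. We do this for $r=5,4,3,2$ in turn.

As $\Omega$ is open, there are $o\in\Omega$ and $\sigma=\sum_jt_j\cdot\mathbf h_{m_j}\in\Sigma$ such that the last four coordinates of $o+\sigma$ vanish. The first coordinate is positive, so after rescaling
$$o+\sigma=(\tfrac12,0,0,0,0).$$
Let $B'$ be the product of the Fermat cubic of dimension $n$ with smooth hypersurfaces of degrees $\lceil t_jn^2\rceil$ in $\P^{m_j}$. Then $n^{-2}\cdot p(B')\rightarrow-o$. If $c$ is small and $n$ is large, $n^{-2}\cdot(\pi-p(B'))$ is close to $o$ for every $\pi=(\pi_r)$ as in the statement. So $\pi-p(B')$ is a rational point of $\Omega$, and is realized by $s_0$ curves. Their product with $B'$ is the required manifold, with $s=s_0+\sum_j(m_j-1)$.
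\end{proof}

\begin{rmk}
The manifolds constructed here have large dimension, which we have not tried to estimate. By \cite{Do1}, those in Corollary \ref{cor} have no constant scalar curvature metric in $c_1(L)$. We do not know whether the same oscillation occurs for surfaces, or for Fano manifolds with the anti-canonical polarization.
\end{rmk}

\end{document}
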